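\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rem}[Prop]{Remark}
\newtheorem{Algo}[Prop]{Algorithm}

\newcommand{\Kb}{\overline{K}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\rB}{\mathsf{B}}
\newcommand{\rD}{\mathsf{D}}
\newcommand{\rU}{\mathsf{U}}

\begin{document}

\title{Stable components of varieties in any dimension and residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

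\begin{abstract}
We show how to find the non-uniruled components of the reduction of a variety, in any fixed dimension and any residue characteristic. For a hypersurface of degree $d$ we construct polynomially many rational maps to affine space, of polynomial degree and independent of the valuation, such that each of these components lies above the Gauss valuation for one of the maps. Over number fields we obtain a polynomial-time algorithm that lists components including all of these, with their function fields and with extensions over which they are reduced. For curves, the list contains every component of the stable reduction, however wild the ramification.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Let $X$ be a variety of dimension $n$ over a field $K$, and let $v_K$ be a non-trivial real valuation on an algebraic closure $\Kb$, with residue field $k$. Up to birational equivalence, a component of a reduction of $X$ is a \emph{Type II valuation}: an extension $v$ of $v_K$ to $\Kb(X)$ whose residue field $k(v)$ has transcendence degree $n$ over $k$. Blowing up creates infinitely many of them, but exceptional divisors over a regular model are ruled (\cite{abh}). The components that are not uniruled are intrinsic to $X$. In this article we explain how to find them from an equation for $X$.

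For curves this is the main step in computing the semistable reduction. The usual method starts from a covering $X\to\BP^1$. If the order of its monodromy group is prime to $p=\operatorname{char}k$, the branch points locate all components (see \cite{bw}). Otherwise a component of positive genus can lie above a small disk containing no branch point. Lehr and Matignon (\cite{lm}) found these disks for cyclic coverings of degree $p$ with equidistant branch locus. Ossen did so for arbitrary coverings of degree $p$ (\cite{thesis}), and very explicitly for plane quartics at $p=3$ (\cite{ossen}), which is our starting point. Schwegele, Stern, and Wewers (\cite{ssw}) treat quartics with non-hyperelliptic reduction at all primes. A recent account of the cases that can be handled is given in \cite{bbwz}.

Less is available in higher dimension. Stern and Wewers (\cite{sw}) study GIT-semistable models of hypersurfaces, but already for quartics such a model can miss components of positive genus. De Jong's alterations (\cite{dj}) imply that the non-uniruled components are finite in number. We know of no earlier polynomial bound on their number valid in all residue characteristics, and of no polynomial-time method for finding them.

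We work with the somewhat larger class of \emph{stable} valuations: those that give a component of the stable reduction of the generic fiber, for every fibration of $X$ by curves (Definition \ref{def-stable}). This class contains all non-uniruled components, all components of the stable reduction of a curve, and, in residue characteristic $0$, all components of the stable limit of a canonically polarized variety. A rational map $\varphi\colon X\dashrightarrow\BA^n$ \emph{detects} $v$ if its coordinates are $v$-units whose residues are algebraically independent over $k$. This means that $v$ lies above the Gauss valuation, so that it appears on the normalization of $\BP^n_{\CO_{\Kb}}$ in $\Kb(X)$.

\begin{ThmA}
For every $n\ge1$ there is a constant $c$ with the following property. Let $K$ be any field and let $X\subset\BA^{n+1}_K$ be an integral hypersurface of degree $d\ge2$. There is a set $\Phi$ of at most $d^c$ dominant $K$-rational maps $X\dashrightarrow\BA^n$, given by rational functions of degree at most $d^c$, such that for every $v_K$, every stable valuation is detected by some $\varphi\in\Phi$. For each $v_K$ there are at most $d^c$ stable valuations.
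\end{ThmA}

Over a number field, one set $\Phi$ thus serves all primes at once. To write down the components, one must also eliminate the ramification of $v$ over $K$. Epp's theorem (\cite{epp}) says that some finite extension does this. We show that it suffices to adjoin one point of $X$ and roots of unity of polynomially bounded order, which leads to our second result.

\begin{ThmB}
Fix $n$. There is a Las Vegas algorithm with polynomial expected running time that takes a number field $K$, a prime $\mathfrak p$ of $K$, and a geometrically integral hypersurface $X\subset\BA^{n+1}_K$, and returns a list of the following data:
\begin{itemize}
\item a finite extension $L/K$ and a prime $\mathfrak q$ above $\mathfrak p$,
\item an extension $v_L$ of the $\mathfrak q$-adic valuation to $L(X)$ with ramification index $1$,
\item the residue field $k(v_L)$, a function field in $n$ variables over a finite field.
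\end{itemize}
For every stable valuation $v$ above $\mathfrak p$, there are an entry of the list and a $K$-embedding $L\to\Kb$ such that $v$ extends $v_L$ and $k(v)=k\cdot k(v_L)$.
\end{ThmB}

For example, if $X$ is birational to a variety with potentially good reduction whose special fiber is not uniruled, then that fiber is found up to birational equivalence. Neither theorem uses resolution of singularities or semistable reduction in dimension greater than one.

The results have limits. The list may contain components that are not stable, and we do not determine which ones are, nor how they meet. A uniruled component in characteristic $p$, such as a unirational K3 surface, is not guaranteed to appear. The exponents are large, and we make no claim of practicality.

\subsection*{Outline}
Stable valuations are introduced in Section \ref{sec-val}. Section \ref{sec-osc} concerns curves. As in \cite{lm} and \cite{ossen}, we expand an equation at a variable base point and study the coefficients. We apply this to a function of maximal contact at the base point, as in the theory of St\"ohr and Voloch (\cite{sv}). If no coefficient vanishes in a disk, then the reduction curves above it turn out to have infinitely many automorphisms preserving a finite set, which forces them to be rational. The argument is the same for every valuation on every field. In Section \ref{sec-loc} we can therefore apply it to the generic fiber of a fibration by curves, in the manner of \cite{dj}, without knowing the valuation on the base. Section \ref{sec-ram} eliminates ramification using an estimate of Tate (\cite{tate}). Section \ref{sec-alg} contains the algorithm and Section \ref{sec-ex} an example.

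\subsection*{Conventions and notations}
Valuations are additive and, unless stated otherwise, real-valued. A bar over an element denotes its residue. Radii of disks are additive too, so the closed disk of radius $\rho$ around $\alpha$ is given by $v(x-\alpha)\ge\rho$. For an integral $K$-variety $X$, we write $\Kb(X)$ for the compositum of $\Kb$ and $K(X)$ in a fixed algebraic closure of $K(X)$. The dimension $n\ge1$ is fixed, we always take $d\ge2$, and constants in $d^{O(1)}$ depend only on $n$. Algorithms use the dense representation of polynomials, and time is counted in bit operations.

\section{Valuations, fibrations, and stable components}\label{sec-val}

\noindent Let $X$ be an integral $K$-variety of dimension $n$. A Type II valuation $v$ is detected by any lift of a transcendence basis of $k(v)/k$, so it is a finite extension of a Gauss valuation. Hence its value group is $v_K(\Kb^\times)$, and $k(v)$ is finitely generated over $k$.

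\subsection*{Analytic curves}
Let $\Omega$ be a complete algebraically closed non-trivially valued field with residue field $\kappa$, and let $Y$ be a smooth connected projective $\Omega$-curve. We use the structure theory of the Berkovich curve $Y^{\an}$ as presented in \cite{bpr}. A Type II point $\eta$ has a reduction curve $C_\eta$ over $\kappa$, whose closed points correspond to the branches at $\eta$. A Type III point has two branches. Every finite set of Type II points lies among the vertices of a skeleton, that is, among the components of a semistable model. The complement of a skeleton is a disjoint union of open disks. Removing a leaf of genus $0$ and its edge from a skeleton leaves a skeleton.

Call a branch at $\eta$ \emph{trivial} if the connected component of $Y^{\an}\setminus\{\eta\}$ containing it is an open disk.

\begin{Def}
A Type II point $\eta$ is \emph{stable} if $C_\eta$ has positive genus or if $\eta$ has at least three non-trivial branches.
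\end{Def}

If $Y$ has genus at least $2$, the stable points are the components of its stable reduction. A Type II point that is not stable lies on the skeleton of an open annulus in $Y^{\an}$.

\subsection*{Fibrations}
By a \emph{fibration} of $X$ we mean a field $K\subseteq F\subset\Kb(X)$ of transcendence degree $n-1$ over $K$. Extend a Type II valuation $v$ to the algebraic closure of $K(X)$. Let $\overline F$ be the algebraic closure of $F$ in that field, and let $\Omega$ be its completion. The compositum $\overline F\cdot K(X)$ is the function field of a smooth projective $\overline F$-curve. Its base change $Y$ to $\Omega$ is the \emph{generic fiber}. Passing to residue fields cannot increase transcendence degrees. So $\kappa$ has transcendence degree $n-1$ over $k$, and $v$ defines a Type II point $\eta\in Y^{\an}$ with $k(v)\subseteq\kappa(C_\eta)$.

\begin{Def}\label{def-stable}
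A Type II valuation $v$ is \emph{stable} if the point $\eta$ is stable for every fibration and every choice of the extension of $v$.
\end{Def}

\begin{Prop}\label{prop-examples}
\begin{enumerate}[(a)]
\item If $k(v)$ is not uniruled over $k$, then $v$ is stable.
\item Let $K$ be complete and discretely valued of residue characteristic $0$, and let $X$ be smooth, projective, and geometrically connected. Let $\CX$ be a stable model in the sense of \cite{kollar}: its relative canonical class is $\BQ$-Cartier and ample, and after every finite base change the pair formed by $\CX$ and its special fiber is log canonical. Then every component of the geometric special fiber is stable.
\end{enumerate}
\end{Prop}
\begin{proof}
Suppose that $\eta$ is not stable for some fibration $F$. We may assume $\Kb\subseteq F$.

(a) We have $k(v)\subseteq\kappa(T)$. Hence $k(v)\subseteq\kappa_0(T)$ for a finitely generated field $\kappa_0/k$ of transcendence degree $n-1$, so $k(v)$ is uniruled.

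(b) Let $v$ be a component of $\CX$. Choose sections $\omega_0,\dots,\omega_r$ of a very ample power $\omega_{\CX/\CO_K}^{[m]}$ that embed $\CX$, with $\omega_0$ a generator at $v$. If $(u_1,\dots,u_n)$ detects a Type II valuation $v'$, then
\[
v'\big(\omega_i/(du_1\wedge\dots\wedge du_n)^m\big)\ge0,
\]
with equality for $v'=v$ and $i=0$. Indeed, after a finite base change $v'$ is a reduced component of a model dominating $\CX$. The form $du_1\wedge\dots\wedge du_n$ generates the relative canonical sheaf there, and the inequality is the log canonical condition.

Take $u_1,\dots,u_{n-1}$ in $F$. Dividing $\omega_i$ by $(du_1\wedge\dots\wedge du_{n-1})^m$ gives a regular $m$-canonical form on $Y$. Write it as $g_i(T)(dT/T)^m$ on an open annulus whose skeleton contains $\eta$. At a Type II point of this skeleton, $du_n$ and $dT/T$ differ by a unit whenever $u_n$ is a unit with non-constant residue, because $\operatorname{char}\kappa=0$. So the Laurent series $g_i$ have valuation $\ge0$ along the whole skeleton, and $g_0$ is a unit at $\eta$. Since $\eta$ is an interior point of the skeleton, the residues of the $g_i$ at $\eta$ are constant. The residues of the $\omega_i/\omega_0$ therefore lie in $\kappa$. But they generate $k(v)$, which has transcendence degree $n$.
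\end{proof}

\section{Osculating functions}\label{sec-osc}

\noindent Let $Y$ be a smooth connected projective curve over $\Omega$ as above, and let $x\colon Y\to\BP^1$ be non-constant. We regard the generic point of $Y$ as a rational point $P$ of the base change of $Y$ to $\Omega(Y)$.

\begin{Def}
An \emph{osculating function} is a non-zero rational function $s$ on this base change whose poles lie in $Y(\Omega)$ and which satisfies $\operatorname{ord}_P(s)>\frac12\deg(s)$.
\end{Def}

Fix an osculating function $s$. Put $z=x(P)$ and $t=x-z$, and fix a non-zero polynomial
\[
H=\sum_{i,j}h_{ij}(z)\,t^iS^j=\sum_{a,i,j}c_{aij}\,z^at^iS^j\in\Omega[z,t,S]
\qquad\text{with}\qquad H(z,t,s)=0.
\]
Let $N$ be a bound for its total degree. A \emph{critical value} is a root of one of the non-zero polynomials $h_{ij}$. A real number $\rho$ is a \emph{critical radius} if
\begin{equation}\label{eq-radius}
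m\rho+e_1v(c_1)+e_2v(c_2)+e_3v(c_3)=0
\end{equation}
for some non-zero coefficients $c_1,c_2,c_3$ of $H$ and integers with $0<|m|\le3N^2$ and $|e_l|\le N$.

We will show that these data locate the stable points. The geometric input is the following lemma over the residue field.

\begin{Lem}\label{lem-homog}
Let $C$ be a smooth connected projective $\kappa$-curve and $u\in\kappa(C)$ a non-constant function. Let $\kappa'\supset\kappa$ be algebraically closed, let $Q\in C(\kappa')\setminus C(\kappa)$, and put $u_0=u(Q)$. Let
\[
\tau=u-u_0\quad\text{(additive case)}\qquad\text{or}\qquad\tau=u/u_0-1\quad\text{(multiplicative case)}.
\]
Suppose that $w\in\kappa'(C)^\times$ is algebraic over $\kappa(\tau)$, and that its order at $Q$ exceeds its order at every other zero of $\tau$. Then $C$ has genus $0$ and $u$ has a single pole. In the multiplicative case $u$ also has a single zero.
\end{Lem}
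\begin{proof}
If $u$ is a $p$-th power in characteristic $p$, replacing it by its $p$-th root does the same to $\tau$ and changes neither hypotheses nor conclusion. So we may assume that $u$ is separable. Its branch points are $\kappa$-rational, whereas $u_0$ is transcendental over $\kappa$. Hence all zeros of $\tau$ are simple.

Let $B$ be the smooth projective $\kappa$-curve with function field $\kappa(\tau,w)$. Since $\tau$ is transcendental over $\kappa'$ and $\kappa$ is algebraically closed, $\kappa(B)$ and $\kappa'$ are linearly disjoint. We obtain a finite map $\psi\colon C_{\kappa'}\to B_{\kappa'}$ through which $\tau$ and $w$ factor. Every point in the fiber of $\psi$ through $Q$ is a simple zero of $\tau$. So $\psi$ is unramified along this fiber, and $w$ has the same order at all its points. By hypothesis the fiber consists of $Q$ alone. Thus $\psi$ is an isomorphism.

For $\lambda\in\kappa^\times$, choose a $\kappa$-automorphism $\iota$ of $\kappa'$ that sends $u_0$ to $u_0+\lambda$, respectively to $\lambda u_0$. The pairs $(C,u)$ and $(B,\tau)$ are defined over $\kappa$. Therefore $\alpha=(\psi^\iota)^{-1}\circ\psi$ is an automorphism of $C_{\kappa'}$ with
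\[
u\circ\alpha=u+\lambda,\qquad\text{respectively}\qquad u\circ\alpha=\lambda u.
\]
So infinitely many automorphisms preserve the set of poles of $u$, and in the multiplicative case also the set of zeros. This forces genus $0$, with at most two points in these sets together. The multiplicative case follows. If $u$ had two poles in the additive case, it would be a Laurent polynomial in a coordinate $T$. The automorphisms $T\mapsto\mu T^{\pm1}$ preserve its constant term, so they cannot send $u$ to $u+\lambda$.
\end{proof}

Now let $\eta\in Y^{\an}$ be of Type II. Its image $x(\eta)$ is the boundary point of a closed disk $\rD$, given by $v(x-\alpha)\ge v(\beta)$ with $\alpha,\beta\in\Omega$. Let $u\in\kappa(C_\eta)$ be the residue of $(x-\alpha)/\beta$.

\begin{Lem}\label{lem-rational}
\begin{enumerate}[(a)]
\item If $\rD$ contains no critical value, then $C_\eta$ has genus $0$ and $u$ has a single pole.
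\item If $\alpha=0$ and $\rho=v(\beta)$ is not a critical radius, then $C_\eta$ has genus $0$ and $u$ has a single pole and a single zero.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\Omega'$ be a completed algebraic closure of $\Omega(Y)$, valued by $\eta$, and let $\kappa'$ be its residue field. It has the same value group as $\Omega$. Take a semistable model of $Y$ on which $\eta$ is a component, and base change it to $\Omega'$. Then $P\in Y(\Omega')$ specializes to the generic point $Q\in C_\eta(\kappa')$. Choose $\gamma\in\Omega^\times$ such that $s/\gamma$ has a non-zero residue $w\in\kappa'(C_\eta)$, and put $u_0=u(Q)$.

No point of the fiber $u^{-1}(u_0)$ is $\kappa$-rational. The formal fiber of such a point is thus an open disk containing no point of $Y(\Omega)$, hence no pole of $s$. The order of $w$ at the point is the number of zeros of $s$ in this disk. More than half of all zeros of $s$ are at $P$. So $w$ satisfies the condition on orders in Lemma \ref{lem-homog}, as does any multiple of $w$ by an element of $\kappa'^\times$.

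(a) The element $z$ lies in $\rD(\Omega')$, and no non-zero $h_{ij}$ has a root in $\rD$. Hence $h_{ij}(z)/h_{ij}(\alpha)$ has residue $1$. The residue of $t/\beta$ is $\tau=u-u_0$. Divide the relation $H(z,t,s)=0$ by an element of least valuation among the $h_{ij}(\alpha)\beta^i\gamma^j\in\Omega$, and reduce. This gives a non-trivial polynomial relation between $\tau$ and $w$ with coefficients in $\kappa$. The additive case of Lemma \ref{lem-homog} applies.

(b) The residues of $z/\beta$ and $t/\beta$ are $u_0$ and $u_0\tau$, where $\tau=u/u_0-1$. Reducing the relation gives
\[
\sum_{(a,i,j)\in J}b_{aij}\,u_0^{a+i}\tau^iw^j=0,\qquad b_{aij}\in\kappa^\times,
\]
where $J$ is the set of triples minimizing $v(c_{aij})+(a+i)\rho+jv(\gamma)$.

We claim that the points $(a+i,j)$ for $(a,i,j)\in J$ are collinear. Otherwise choose three non-collinear ones $(k_l,j_l)$, with coefficients $c_l$, and put $(e_1,e_2,e_3)=(j_2-j_3,\,j_3-j_1,\,j_1-j_2)$. Then $\sum e_l=\sum e_lj_l=0$ and $m=\sum e_lk_l\ne0$. Taking this combination of the three equal values gives \eqref{eq-radius}, which is excluded.

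As $u_0$ and $\tau$ are algebraically independent over $\kappa$, the index $j$ is not constant on $J$. So $a+i=e'+ej$ on $J$, with $e,e'\in\BQ$. Choosing roots of $u_0$ in $\kappa'$, we get
\[
\sum_{(a,i,j)\in J}b_{aij}\,\tau^i(u_0^ew)^j=0.
\]
This relation is non-trivial because $(i,j)$ determines $a$. The multiplicative case of Lemma \ref{lem-homog} applies to $u_0^ew$.
\end{proof}

\begin{Lem}\label{lem-disks}
Let $\rB\subset(\BA^1)^{\an}$ be an open disk with Type II boundary point $\xi$, containing no critical value. Then every connected component $\rU$ of $x^{-1}(\rB)$ is an open disk.
\end{Lem}
\begin{proof}
Choose a skeleton $\Sigma$ whose vertices include $x^{-1}(\xi)$ and which has no leaf of genus $0$ outside this set. Suppose that $\Sigma$ meets $\rU$. By compactness there is $\zeta\in\Sigma\cap\rU$ for which $x(\zeta)$ has the smallest diameter. All branches of $\Sigma$ at $\zeta$ must map to the branch pointing towards $\infty$. There is only one such branch at $\zeta$. For Type II this is Lemma \ref{lem-rational}(a), and for Type III the two branches at $\zeta$ map onto the two branches at $x(\zeta)$. So $\zeta$ is a leaf, of genus $0$ by Lemma \ref{lem-rational}(a), a contradiction. Hence $\rU$ is a connected component of $Y^{\an}\setminus\Sigma$.
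\end{proof}

\begin{Thm}\label{thm-curve}
Let $\eta$ be a Type II point above the boundary point of the closed disk $\rD$.
\begin{enumerate}[(a)]
\item If $\eta$ is stable, then $\rD$ contains a critical value.
\item Suppose that $\rD$ is centered at $0$ and that its radius $\rho$ is not critical. Then $\eta$ has genus $0$, exactly one branch at $\eta$ points towards $x=0$, exactly one points towards $x=\infty$, and all others are trivial. In particular, $\eta$ is not stable.
\end{enumerate}
\end{Thm}
\begin{proof}
If $\rD$ contains no critical value, then by Lemmas \ref{lem-rational}(a) and \ref{lem-disks} the point $\eta$ has genus $0$ and at most one non-trivial branch. This proves (a). In (b), the Newton polygons of the $h_{ij}$ show that no critical value has valuation $\rho$. So Lemma \ref{lem-disks} applies to all residue classes of $\rD$ other than that of $0$, and Lemma \ref{lem-rational}(b) gives the rest.
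\end{proof}

\section{Locating the stable components}\label{sec-loc}

\noindent We return to an integral variety $X$ of dimension $n$ over an arbitrary field $K$. None of the constructions in this section involves a valuation.

\begin{Def}
A \emph{presentation of size $\le d$} consists of a transcendence basis $x=(x_1,\dots,x_n)$ of $K(X)/K$ and a generator $y$ of the separable closure of $K(x)$ in $K(X)$, whose monic minimal polynomial $f$ lies in $K[x][y]$ and has total degree at most $d$.
\end{Def}

\begin{Lem}\label{lem-change}
Let $Z\subset\BA_K^{n+1}$ be an integral hypersurface of degree $\le d$. Every transcendence basis $x'$ of $K(Z)/K$ given by rational functions of degree $\le d$ is part of a presentation of $Z$ of size $d^{O(1)}$.
\end{Lem}
\begin{proof}
By B\'ezout's theorem, $D=[K(Z):K(x')]\le d^{O(1)}$. Let $q$ be the largest power of the characteristic exponent of $K$ with $q\le D$. The $q$-th powers of the coordinates $z_0,\dots,z_n$ generate the separable closure of $K(x')$. Each pair of distinct embeddings of this closure agrees on $y'=\sum\lambda^iz_i^q$ for at most $n$ values $\lambda\in K(x')$. So $y'$ is a generator for some $\lambda$ among the first $nD^2+1$ powers of $x_1'$. By B\'ezout's theorem again, the image of $Z$ under $(x',y')$ has an equation of degree $d^{O(1)}$. Multiply $y'$ by the leading coefficient of this equation.
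\end{proof}

Applied to the hypersurface $f=0$, the lemma allows us to replace the basis of a presentation of $X$ by another basis in $K(x)$, at polynomial cost.

\begin{Lem}\label{lem-H}
Given a presentation of size $\le d$, put $F=K(x_1,\dots,x_{n-1})$. There is a non-zero polynomial
\[
H\in K[x_1,\dots,x_{n-1}][z,t,S]
\]
of total degree $d^{O(1)}$ with the following property. For every Type II valuation, the generic fiber $Y$ of the fibration $F$ carries an osculating function $s$ with $H(z,t,s)=0$, where $z=x_n(P)$ and $t=x_n-z$.
\end{Lem}
\begin{proof}
We suppress $x_1,\dots,x_{n-1}$ from the notation. Let $F(z,y_0)$ be a copy of $F(x_n,y)$, and let $y(t)\in F(z,y_0)[[t]]$ be the solution of $f(z+t,y(t))=0$ with $y(0)=y_0$. Among the non-zero series
\[
s=\sum_{i+j\le d}a_{ij}\,t^iy(t)^j,\qquad a_{ij}\in F(z,y_0),
\]
choose one of maximal order $\nu$. This maximum is unchanged by extension of the field of coefficients.

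The functions $x_n,y$ map $Y$ onto an integral plane curve of some degree $e\le d$. On its normalization $Y_0$, the function $t$ is a local parameter at the generic point. The polynomials of degree $\le d$ restrict to a space of functions on $Y_0$ of dimension $ed+1-\binom{e-1}{2}$. These functions have degree $\le ed$, and their poles lie on the line at infinity. Hence
\[
\frac{ed}{2}<ed-\binom{e-1}{2}\le\nu\le d^2,
\]
and $s$ is an osculating function on $Y_0$. The map $Y\to Y_0$ is purely inseparable, so it multiplies orders and degrees by the same factor. Thus $s$ is osculating on $Y$.

For $k\ge1$, the $k$-th coefficient of $y(t)$ is a polynomial of degree $\le(2k-1)d$ divided by $f_y(z,y_0)^{2k-1}$. This follows by induction after substituting $t=f_y^2t'$ and $y=y_0+f_yy'$. Since $\nu\le d^2$, the $a_{ij}$ are found by linear algebra modulo $t^{d^2+1}$. By Cramer's rule we may take them to be polynomials of degree $d^{O(1)}$ in $x_1,\dots,x_{n-1},z,y_0$. Let $H$ be the characteristic polynomial of multiplication by $\sum a_{ij}t^iy^j$ on
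\[
R[y_0,y]/\big(f(z,y_0),f(z+t,y)\big),\qquad R=K[x_1,\dots,x_{n-1},z,t].
\]
This is a free $R$-module of rank $\le d^2$, which gives the degree bound.
\end{proof}

To a presentation with basis $x$ we now attach two subsets of $K(x)\setminus F$. In the notation of Section \ref{sec-osc} for the polynomial $H$, they are
\begin{align*}
\mathcal A(x)&=\{h_{ij}(x_n)\mid\deg_zh_{ij}>0\},\\
\mathcal B(x)&=\{x_n^mc_1^{e_1}c_2^{e_2}c_3^{e_3}\mid m,c_l,e_l\text{ range over the choices allowed in \eqref{eq-radius}}\}.
\end{align*}
Both have $d^{O(1)}$ elements, each of degree $d^{O(1)}$. A \emph{step} consists of two changes of presentation, made with Lemma \ref{lem-change}:
\begin{enumerate}[(i)]
\item choose $h\in\mathcal A(x)$ and pass to the basis $x'=(x_1,\dots,x_{n-1},h)$;
\item choose $g\in\mathcal B(x')$ and pass to the basis $(g,x_1,\dots,x_{n-1})$.
\end{enumerate}

\begin{Thm}\label{thm-main}
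Given a presentation of size $\le d$, let $\Phi$ be the set of bases obtained from it by $n$ steps. Then $\Phi$ has $d^{O(1)}$ elements. Each consists of rational functions in $x$ of degree $d^{O(1)}$ and is part of a presentation of size $d^{O(1)}$. For every $v_K$, every stable valuation is detected by an element of $\Phi$.
\end{Thm}
\begin{proof}
The bounds follow from the two lemmas, because the number of steps is fixed.

Let $v$ be stable. Suppose that, for some $0\le r<n$, the first $r$ elements of the current basis $x$ are $v$-units with algebraically independent residues. It suffices to find a step after which this holds for $r+1$.

Consider the fibration $F=K(x_1,\dots,x_{n-1})$ and the stable point $\eta\in Y^{\an}$ defined by $v$. The point $x_n(\eta)$ is the boundary point of a closed disk $\rD$. By Theorem \ref{thm-curve}(a), some $h\in\mathcal A(x)$ has a root in $\rD$. Then $h(\eta)$ is the boundary point of $h(\rD)$, which is the disk of radius $v(h)$ around $0$.

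The basis $x'=(x_1,\dots,x_{n-1},h)$ defines the same fibration, so $Y$ and $\eta$ do not change. By Theorem \ref{thm-curve}(b) for the coordinate $h$, the radius $v(h)$ is critical. This says that $v(g)=0$ for some $g\in\mathcal B(x')$. We have $g=ch^m$ with $c\in F^\times$ and $m\ne0$. As $h(\rD)$ is centered at $0$, the residue of $g$ is transcendental over $\kappa$. Since $\kappa$ contains $\bar x_1,\dots,\bar x_r$, the residues of $g,x_1,\dots,x_r$ are algebraically independent over $k$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose $n$ of the ambient coordinates that form a transcendence basis, and apply Lemma \ref{lem-change} and Theorem \ref{thm-main}. The number of valuations detected by $\varphi\in\Phi$ is at most the separable degree of $\varphi$, which is $d^{O(1)}$.
\end{proof}

The theorem also applies to singularities over a field, in any characteristic.

\begin{Cor}
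Let $Z\subset\BA_k^{n+2}$ be an integral hypersurface of degree $\le d$ over an algebraically closed field $k$. There are at most $d^{O(1)}$ non-uniruled prime divisors over $Z$ with center in the singular locus.
\end{Cor}
\begin{proof}
We may assume that $Z$ is singular. Some partial derivative $t$ of its equation is non-zero on $Z$. It vanishes on the singular locus, so it is transcendental over $k$. Complete $t$ to a transcendence basis by ambient coordinates. Lemma \ref{lem-change} gives a presentation of size $d^{O(1)}$, which we regard as a presentation of $k(Z)$ over $K=k(t)$. Each divisor in question gives a valuation with $v(t)=1$. An extension of $v$ to $\Kb\cdot k(Z)$ is of Type II, and its residue field is finite over that of $v$, hence not uniruled. By Proposition \ref{prop-examples}(a) and Theorem \ref{thm-main}, $v$ extends the $t$-adic Gauss valuation of $K(\varphi)$ for some $\varphi\in\Phi$. Now count as before.
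\end{proof}

\section{Eliminating ramification}\label{sec-ram}

\noindent In this section $K$ is a finite extension of $\BQ_p$ with ramification index $e_K$, and $v_K(p)=1$. We assume that $X$ is geometrically integral, and fix a presentation of size $\le d$ with $f\in\CO_K[x][y]$. Put $D=\deg_yf$.

Let $v_1,\dots,v_r$ be the valuations on $\Kb(X)$ detected by $x$, and put $v_0=\min_jv_j$. Let $A$ be the integral closure of $\Kb[x]$ in $\Kb(X)$, and set $A^\circ=\{g\in A\mid v_0(g)\ge0\}$. Denote the image of $A^\circ$ in $\prod_jk(v_j)$ by $\overline A$. An element $g\in A$ has a characteristic polynomial $\chi_g=T^D+\sum_i a_iT^{D-i}$ with $a_i\in\Kb[x]$, and its Newton polygon gives
\begin{equation}\label{eq-spectral}
v_0(g)=\min_i v_0(a_i)/i.
\end{equation}
So evaluation at a $\Kb$-point $P$ of $\operatorname{Spec}A$ with integral $x$-coordinates induces a homomorphism $\overline A\to k$, the \emph{reduction} of $P$. If $f(z,y)$ is separable, then the points above $z\in\Kb^n$ correspond to its roots.

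\subsection*{Generators of bounded degree}
Let $L/K$ be a finite extension with residue field $k_L$. For $\gamma\in\BQ$ put
\[
R_\gamma=\{g\in L(X)\mid v_0(g)\ge\gamma\}\big/\{g\in L(X)\mid v_0(g)>\gamma\}.
\]
This is a vector space over $k_L(x)$. By the approximation theorem it is the product of the corresponding spaces for the extensions of the Gauss valuation to $L(X)$. In particular, $R_0$ is the product of their residue fields.

Let $V_m$ be the $L$-span of the monomials $x^ay^j$ with $j<D$ and $|a|+dj\le m$, and let $W_{m,\gamma}\subseteq R_\gamma$ consist of the classes represented in $V_m$. We have $V_mV_{m'}\subseteq V_{m+m'}$. For $g\in V_m$ we have $\deg a_i\le im$, since the conjugates of $y$ have order at least $-d$ at infinity. The next lemma is a dimension count in the spirit of \cite{bl}.

\begin{Lem}\label{lem-span}
\begin{enumerate}[(a)]
\item If a $k_L$-subspace $W\subseteq W_{m,\gamma}$ spans a $k_L(x)$-space of dimension $s$, then $\dim W\le s\binom{m+n}{n}$.
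\item For $m=nd^3$ and every $\gamma$, the space $W_{m,\gamma}$ spans $R_\gamma$ over $k_L(x)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) Division by a constant $c\in\Kb$ of valuation $\gamma$ embeds $R_\gamma$ in $\prod_jk(v_j)$. Order $\BQ^n$ by total degree, then lexicographically. The leading exponent $E$ of an element of $k(x)$ is the negative of a valuation with values in $\BZ^n$. For $b\in\prod_jk(v_j)$, let $E(b)\in\BQ^n$ be the maximum over all extensions of $E$ to all factors. If $b\neq0$ is the residue of $g/c$ with $g\in V_m$, then the Newton polygon of the reduction of $\chi_{g/c}$ shows that $E(b)=E(a)/i$ for some $i$ and some polynomial $a$ of degree $\le im$. So $E(b)$ lies in the simplex of non-negative vectors with sum $\le m$. Each class in $\BQ^n/\BZ^n$ has at most $\binom{m+n}{n}$ points in this simplex.

Filter $W$ by $E$. In each class modulo $\BZ^n$, choose a graded piece of maximal dimension and lift a basis of it. All these lifts together are linearly independent over $k_L(x)$: in a relation, the terms with largest $E$ would belong to one class and give a $k_L$-linear relation in the chosen piece. The chosen dimensions therefore add up to at most $s$, and (a) follows.

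(b) Let $\gamma$ run over representatives of $\BQ/v_K(L^\times)$. Lifts of bases of the $R_\gamma$ are linearly independent over $L(x)$, so $\sum\dim R_\gamma\le D$. Since $L$ is complete and discretely valued, $V_m$ has an orthogonal basis for $v_0$. Hence
\[
\sum_\gamma\dim W_{m,\gamma}=\sum_{j<D}\binom{m-dj+n}{n}>D\Big(1-\frac{nd^2}{m}\Big)\binom{m+n}{n}\ge(D-1)\binom{m+n}{n}.
\]
By (a), the dimensions of the $k_L(x)$-spans of the $W_{m,\gamma}$ add up to at least $D$.
\end{proof}

From now on $m=nd^3$. Taking $L$ large, we see that the residues of the elements of $(V_m\otimes_L\Kb)\cap A^\circ$ span $\prod_jk(v_j)$ over $k(x)$.

\begin{Lem}\label{lem-point}
There is a non-zero $\Delta\in k[x]$ of degree $\le2md^3$ with the following property. For every $z\in\CO_{\Kb}^n$ with $\Delta(\bar z)\ne0$ and every $j$, there is a root $y_0$ of $f(z,y)$ such that the inertia group of $K(z,y_0)$ fixes $v_j$ and acts trivially on $k(v_j)$.
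\end{Lem}
\begin{proof}
As $k$ is infinite, there is $g\in(V_m\otimes_L\Kb)\cap A^\circ$ whose residue takes distinct values under the distinct $k(x)$-homomorphisms from $\prod_jk(v_j)$ to an algebraic closure of $k(x)$. Let $q$ be the largest power of $p$ with $q\le d$. Then $b=\bar g^q$ generates the maximal \'etale subalgebra of $\prod_jk(v_j)$. Its minimal polynomial $\mu\in k[x][T]$ has a non-zero discriminant of degree $\le md^3$. Let $\Delta$ be the product of this discriminant and a non-zero reduction of a constant multiple of the discriminant of $f$. The second factor has degree $\le d^3$.

The scheme $Z=\operatorname{Spec}k[x,1/\Delta][b]$ is finite \'etale over $\operatorname{Spec}k[x,1/\Delta]$. It is the normalization of this base in the maximal \'etale subalgebra. So the inertia group of $K$ acts on $Z$ over the base, and the connected components of $Z$ correspond to the $v_j$.

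The reduction of a point $P$ above $z$ determines a $k$-point of $Z$. Every $k$-point above $\bar z$ arises in this way, since $\mu(\bar z,T)$ divides the reduction of $\chi_{g^q}(z,T)=\prod_P(T-g(P)^q)$. Choose $P=(z,y_0)$ reducing to the component of $v_j$. The inertia group of $K(P)$ fixes the reduction of $P$. An automorphism of a connected \'etale cover with a fixed point is the identity. So this group fixes $v_j$ and acts trivially on the separable closure of $k(x)$ in $k(v_j)$, hence on $k(v_j)$.
\end{proof}

\subsection*{Points with the same reduction}
Theorem \ref{thm-curve}(b) has a second use. It bounds from below the order of congruence of two points in a fiber that have the same reduction.

\begin{Lem}\label{lem-gap}
There is an explicit $\varepsilon>0$, depending only on $d$ and $e_K$, with $1/\varepsilon\le e_Kd^{O(1)}$ and the following property. Let $z\in\CO_{K^{\ur}}^n$ be such that $f(z,y)$ is separable, and let $P,P'$ be points above $z$ with the same reduction. Then
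\[
v_K\big(g(P)-g(P')\big)\ge\varepsilon\qquad\text{for all }g\in A^\circ.
\]
\end{Lem}
\begin{proof}
Translate so that $z=0$. Give $F=K^{\ur}(\theta_1,\dots,\theta_n)$ the Gauss valuation, and let $\Omega$ be a completed algebraic closure. Let $Y$ be the smooth projective model of the possibly reducible $\Omega$-curve $f(T\theta,y)=0$. It contains $P$ and $P'$ above $T=0$. Apply Lemma \ref{lem-H} with $n=1$ to each irreducible factor of $f(T\theta,y)$ over $F$. The resulting polynomials $H$ have coefficients in $F$ and degree at most an explicit $N\le d^{O(1)}$. The value group of $F$ is $\frac1{e_K}\BZ$, so there is no critical radius in the interval $(0,\rho_0)$, where $\rho_0=1/(3N^2e_K)$. We put $\varepsilon=\rho_0/d$.

\emph{Step 1: $P$ and $P'$ lie in the same connected component of $\{v(T)>0\}\subset Y^{\an}$.} Let $\rU$ be the component of $P$, and let $S$ be the set of points of $\rU$ above $0$. Each point $Q$ above $0$ gives a root $y_Q\in\Kb[[x]]$ of $f$. Write $f=f_1f_2$ with $f_1=\prod_{Q\in S}(y-y_Q)$. Then $f_1(T\theta,y)$ is the characteristic polynomial of $y$ for the finite map from $\rU$ to the open unit disk. Its coefficients are therefore power series in $T$ with integral coefficients. Since $\theta$ carries the Gauss valuation, $f_1\in\CO_{\Kb}[[x]][y]$. The same holds for $f_2$.

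The inverse image of the closed unit polydisk in $\operatorname{Spec}A$ is a normal equidimensional affinoid over the completion of $\Kb$. By \eqref{eq-spectral} its canonical reduction is $\operatorname{Spec}\overline A$. By Bosch's theorem (\cite[Satz 6.1]{bosch}), the formal fibers of a reduced equidimensional affinoid over an algebraically closed field are connected. The formal fiber containing $P$ and $P'$ is thus connected and normal, hence irreducible. It lies above the open unit polydisk, and $f_1f_2=0$ on it. Since $f_2(P)\ne0$, we get $f_1(P')=0$, that is, $P'\in S$.

\emph{Step 2: an injective path from $P$ to $P'$ in $\rU$ stays in $\{v(T)\ge\rho_0\}$.} Otherwise let $\rho\in(0,\rho_0)$ be the minimum of $v(T)$ on the path, and let $\zeta$ be the first point where it is attained. Then $\zeta$ lies above the boundary point of the disk of radius $\rho$ around $0$, and the path arrives along a branch pointing towards $0$. There is only one such branch, by Theorem \ref{thm-curve}(b) if $\zeta$ is of Type II. By minimality, the path cannot leave towards $\infty$. If $\zeta$ is of Type III, no branch remains. If it is of Type II, each remaining branch leads into an open disk on which $v(T)=\rho$, and the path cannot leave this disk without returning to $\zeta$. Both cases are impossible.

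\emph{Step 3.} An element $g\in A^\circ$ defines a regular function on $\rU$. Since $\chi_g$ has integral coefficients and $\chi_g(T\theta,g)=0$, we have $v(\chi_g(0,g))\ge\rho_0$ along the path. So $g$ maps the path into the union of the closed disks of radius $\rho_0/d$ around the roots of $\chi_g(0,\cdot)$. Any two of these disks are equal or disjoint. By connectedness, $g(P)$ and $g(P')$ lie in the same one.
\end{proof}

\subsection*{Cyclotomic base change}
We need a quantitative form of Tate's estimate \cite[\S3.2]{tate}.

\begin{Lem}\label{lem-tate}
Let $\BQ_p^{\ur}\subseteq M_0\subseteq M$ with $[M:\BQ_p^{\ur}]\le E$, and put $u=\lceil2+2\log_pE\rceil$. For every $l\ge u$ there is $\alpha\in M(\mu_{p^l})$ whose trace to $M_0(\mu_{p^l})$ is $1$ and which satisfies $v_K(\alpha)\ge-(u+1)p^{u-l}$.
\end{Lem}
\begin{proof}
Write $Q=\BQ_p^{\ur}$, and let $G^s$ be the upper ramification groups of its absolute Galois group. For a finite extension $M'/Q$, let $o_{M'}(s)$ be the degree of $M'$ over its subfield fixed by $G^s$. The different of $M'/Q$ has valuation
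\[
\int_{-1}^\infty\big(1-1/o_{M'}(s)\big)\,ds
\]
(\cite[Lemma 2.1]{cg}). For $M'=M$ this valuation is at most $1+\log_pE$ (\cite[III, \S6]{serre}). The integrand is at least $1/2$ as long as $G^s$ does not fix $M$. Hence $G^s$ fixes $M$ for $s\ge u$.

It follows that the integrands for $M(\mu_{p^l})$ and $Q(\mu_{p^l})$ agree for $s\ge u$. For $s\le u$ they differ by at most $1/o_{Q(\mu_{p^l})}(s)\le p^{u-l}$. So the different of $M(\mu_{p^l})$ over $Q(\mu_{p^l})$, and hence over $M_0(\mu_{p^l})$, has valuation at most $(u+1)p^{u-l}$. Finally, the trace maps the inverse different onto the ring of integers.
\end{proof}

Define $l=0$ if $p>d$. If $p\le d$, take $E=e_Kd^2$ and let $l\geq u$ be minimal with $(u+1)p^{u-l}<\varepsilon$. In both cases
\begin{equation}\label{eq-l}
p^l\le(e_Kd)^{O(1)}.
\end{equation}

\begin{Thm}\label{thm-epp}
Let $v=v_j$. Let $z\in\CO_{K^{\ur}}^n$ and $y_0$ be as in Lemma \ref{lem-point}, and let $L$ be a finite extension of $K(z,y_0,\mu_{p^l})$. Then the restriction $v_L$ of $v$ to $L(X)$ has ramification index $1$ over $L$, and $k(v)=k\cdot k(v_L)$.
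\end{Thm}
\begin{proof}
First let $L=K(z,y_0,\mu_{p^l})$. Given a non-zero $g\in L[x,y]$, we must show $v(g)\in v_K(L^\times)$.

By approximation there is $b\in A^\circ$ with $v(b)=0$ and $v_i(b)>0$ for $i\ne j$. If $h\in A$ and $c\in\Kb^\times$ have the same valuation under $v$, then $b^Nh/c\in A^\circ$ for large $N$. Consequently, at every point $P$ with integral $x$-coordinates where $b(P)$ is a unit,
\begin{equation}\label{eq-eval}
v_K(h(P))\ge v(h)\qquad\text{for all }h\in A.
\end{equation}

Choose $c$ and $N$ in this way for $h=g$. The element $b^{N+1}g/c$ has $v_0=0$, so by \eqref{eq-spectral} a non-leading coefficient of its characteristic polynomial has non-zero reduction. Choose $z'\in\CO_{K^{\ur}}^n$ at which this coefficient is a unit and $f(z',y)$ is separable. Then $b^{N+1}g/c$ is a unit at some point $P$ above $z'$. Both factors $b$ and $b^Ng/c$ lie in $A^\circ$. So $b(P)$ is a unit and $v_K(g(P))=v(g)$.

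Let $\sigma\in\operatorname{Gal}(\Kb/L^{\ur})$. The point $\sigma P$ also lies above $z'$. For $h\in A^\circ$, Lemma \ref{lem-point} gives $v(\sigma^{-1}h-h)>0$. By \eqref{eq-eval} we get, modulo the maximal ideal,
\[
h(\sigma P)=\sigma\big((\sigma^{-1}h)(P)\big)\equiv(\sigma^{-1}h)(P)\equiv h(P).
\]
So $P$ and $\sigma P$ have the same reduction. Applying Lemma \ref{lem-gap} to $b^N$ and to $b^Ng/c$ yields
\[
v_K\big(\sigma(g(P))-g(P)\big)\ge v(g)+\varepsilon.
\]

There is $\alpha\in L^{\ur}(P)$ with trace $1$ to $L^{\ur}$ and $v_K(\alpha)>-\varepsilon$. If $p>d$, take the inverse of the degree. Otherwise use Lemma \ref{lem-tate} with $M_0=K^{\ur}(y_0)$ and $M=M_0(P)$. Summing over the $L^{\ur}$-embeddings of $L^{\ur}(P)$, we find that
\[
\operatorname{Tr}\big(\alpha g(P)\big)-g(P)=\sum_\sigma\sigma(\alpha)\big(\sigma(g(P))-g(P)\big)
\]
has valuation greater than $v(g)$. So $\operatorname{Tr}(\alpha g(P))\in L^{\ur}$ has valuation $v(g)$, as required.

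The remaining claims follow by splitting a finite extension $L'/L$ into its unramified and totally ramified parts. The first part keeps the value group of $v_L$ and only adjoins constants to its residue field. If the second has degree $e$, it enlarges the value group by a factor at least $e$. By the fundamental inequality this factor is exactly $e$, and the residue field does not change.
\end{proof}

\section{The algorithm}\label{sec-alg}

\noindent Now let $K$ be a number field. For a finite extension $L$ with a prime $\mathfrak q$, the fields $L(x)$ and $L_{\mathfrak q}(x)$ have the same completion for the Gauss valuation. So the extensions of this valuation to $L(X)$ and to $L_{\mathfrak q}(X)$ correspond to each other, with the same value groups and residue fields, and Section \ref{sec-ram} applies. We specify such an extension by an element of $L[x,y]$ that is a unit for it and has positive value for all the others.

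We use standard polynomial-time algorithms for the following tasks: linear algebra over $\BZ$ and over polynomial rings in a bounded number of variables; arithmetic and factoring of polynomials over number fields (see \cite{hwl}); computing $p$-maximal orders and their ideals (\cite{bul}); and factoring polynomials in a bounded number of variables over finite fields (\cite{akl}). Randomness enters only through factoring over finite fields.

\begin{Lem}\label{lem-residue}
Given $L$, $\mathfrak q$, and a presentation of $X_L$ whose equation is integral at $\mathfrak q$, one can compute in expected polynomial time all extensions of the Gauss valuation to $L(X)$ that have ramification index $1$, together with their residue fields.
\end{Lem}
\begin{proof}
For any $B$ there is a set $Z_B$ of more than $B$ algebraic integers that have distinct residues at each prime above $p$ and generate a field of degree $B^{O(1)}$ unramified at $p$. If $p>B$, take $\{0,\dots,B\}$. Otherwise take the $(q-1)$-th roots of unity, where $q$ is the least power of $p$ exceeding $B+1$.

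A polynomial of degree $\le B$ attains its Gauss valuation on $Z_B^n$. Take $B=dm'$. By \eqref{eq-spectral}, for $g\in V_{m'}$ the value $v_0(g)$ is the least valuation of $g(P)$, where $P$ runs over the points of $f=0$ above $Z_B^n$. Each of these points is defined over a number field of polynomial degree. The conditions $v_0(g)\ge\gamma$ and $v_0(g)>\gamma$ thus say that the $g(P)$ lie in explicit fractional ideals, locally above $\mathfrak q$. They can be imposed one point at a time, without forming a compositum. Hence $W_{m',\gamma}$, lifts of a basis, and the class of a given element are computable in time polynomial in $m'$ and the input. Only polynomially many classes $\gamma$ modulo the value group of $L$ occur, since all ramification indices are at most $d$.

Suppose that $s+1\le d+1$ elements of $W_{2m,0}$ are linearly dependent over $k_L(x)$. Put $m'=2mn(d+1)$. By Lemma \ref{lem-span}(a), their products with the monomials of degree $\le m'$ span a $k_L$-space of dimension at most
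\[
s\binom{2m+m'+n}{n}<(s+1)\binom{m'+n}{n}.
\]
So a relation can be found by linear algebra in $W_{2m+m',0}$. Using Lemma \ref{lem-span}(b), we select a basis of $R_0$ from $W_{m,0}$ and compute its structure constants.

As in Lemma \ref{lem-change}, one of polynomially many combinations of the basis elements separates all homomorphisms from $R_0$ to an algebraic closure of $k_L(x)$. Factoring the minimal polynomials of these combinations therefore splits $R_0$ into fields. For each factor, clear the denominators of its idempotent and lift the result to $b\in L[x,y]$. This element specifies the corresponding valuation. The ramification index is $1$ if and only if $b$ annihilates $R_\gamma$ for all $\gamma$ outside the value group of $L$. By Lemma \ref{lem-span}(b), this can be tested on bases of the $W_{m,\gamma}$.
\end{proof}

\begin{Algo}\label{alg}
Input: a number field $K$, a prime $\mathfrak p$, and a geometrically integral hypersurface $X\subset\BA_K^{n+1}$.
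\begin{enumerate}[(1)]
\item Compute the set $\Phi$ of Theorem \ref{thm-main}.
\item For each $\varphi\in\Phi$, do the following.
\begin{itemize}
\item[(2a)] Take the presentation with basis $\varphi$, and rescale $y$ so that $f$ is integral at $\mathfrak p$. Let $d$ now denote its size. Put $m=nd^3$ and $Z=Z_{2md^3}$, and choose $l$ as in \eqref{eq-l}.
\item[(2b)] For each $z\in Z^n$ and each irreducible factor of $f(z,y)$ over $K(Z,\mu_{p^l})$, let $L$ be the extension of that field defined by the factor.
\item[(2c)] For each such $L$ and each prime $\mathfrak q$ above $\mathfrak p$, output the valuations and residue fields given by Lemma \ref{lem-residue}.
\end{itemize}
\end{enumerate}
\end{Algo}

\begin{proof}[Proof of Theorem B]
A stable valuation $v$ is detected by some $\varphi\in\Phi$. The polynomial $\Delta$ of Lemma \ref{lem-point} does not vanish on the whole reduction of $Z^n$. So one of the fields $L$ in (2b), with a suitable embedding and the prime $\mathfrak q$ it induces, satisfies the hypothesis of Theorem \ref{thm-epp} for $v$. Hence $v_L$ is output in (2c), and $k(v)=k\cdot k(v_L)$.

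The proofs of Lemmas \ref{lem-change} and \ref{lem-H} use truncated power series, determinants, and algebraic relations of polynomially bounded degree, which are found by linear algebra. All of this takes place in a bounded number of variables, so each construction runs in polynomial time. They are nested to depth $O(n)$, with polynomially many choices at each level. Thus (1) takes polynomial time. By \eqref{eq-l}, step (2b) produces polynomially many fields, each by a bounded number of extensions of polynomial degree. Lemma \ref{lem-residue} bounds the time for (2c).
\end{proof}

\section{An example over $\BQ_2$}\label{sec-ex}

\noindent The polynomial $H$ can be written down by hand for an elliptic curve $y^2=f(x)$ with $f=x^3+ax+b$. The tangent line at $P=(z,y_0)$ gives the function
\[
s=2y_0y-2f(z)-f'(z)t.
\]
It has degree $3$ and a double zero at $P$, so it is osculating. Eliminating $y_0$ and $y$ gives
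\[
H=S^2+2\big(2f(z)+f'(z)t\big)S-\psi(z)t^2-4f(z)t^3,\qquad\psi=2ff''-f'^2.
\]
Here $\psi=3z^4+6az^2+12bz-a^2$ is the $3$-division polynomial. By Theorem \ref{thm-curve}(a), at every prime of potentially good reduction the disk below the point of genus $1$ contains a root of $f$, of $f'$, or of $\psi$.

Take $f=x^3-x$ over $\BQ_2$, with $v(2)=1$. The discriminant is $64$, so the coordinate on a Weierstrass model with good reduction has the form $(x-r)/2$. On that model the $3$-division polynomial has unit leading coefficient, so we may take for $r$ any root of $\psi=3z^4-6z^2-1$. From $r^2=1\pm2/\sqrt3$ we obtain
\[
v(r)=0,\qquad v(r\pm1)=\tfrac12,\qquad v\big(r\pm1/\sqrt3\big)=\tfrac34.
\]
The disk $v(x-r)\ge1$ thus contains neither a branch point nor a root of $f'$. It is located by the coefficient of $t^2$ in $H$.

\begin{Rem}
On a smooth plane quartic, an osculating conic at $P$ gives a function of degree at most $8$ that vanishes to order at least $5$. So Theorem \ref{thm-curve} applies with this one function at every prime. This includes hyperelliptic reduction at $p=2$, which is covered by neither \cite{ossen} nor \cite{ssw}.
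\end{Rem}

\begin{thebibliography}{99}
\bibitem{abh} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).
\bibitem{bpr} M. Baker, S. Payne, J. Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. 605 (2013).
\bibitem{bosch} S. Bosch, \emph{Eine bemerkenswerte Eigenschaft der formellen Fasern affinoider R\"aume}, Math. Ann. 229 (1977).
\bibitem{bl} S. Bosch, W. L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. 270 (1985).
\bibitem{bbwz} I. Bouw, G. Bruno, S. Wewers, X. Zhang, \emph{Weil--Deligne representations of curves via semistable reduction}, arXiv:2612.27515.
\bibitem{bw} I. Bouw, S. Wewers, \emph{Computing $L$-functions and semistable reduction of superelliptic curves}, Glasgow Math. J. 59 (2017).
\bibitem{bul} J. Buchmann, H. W. Lenstra, \emph{Approximating rings of integers of number fields}, J. Th\'eor. Nombres Bordeaux 6 (1994).
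\bibitem{cg} J. Coates, R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).
\bibitem{dj} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem{epp} H. Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973); correction by F.-V. Kuhlmann, arXiv:1003.5687.
\bibitem{kollar} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.
\bibitem{lm} C. Lehr, M. Matignon, \emph{Wild monodromy and automorphisms of curves}, Duke Math. J. 135 (2006).
\bibitem{akl} A. K. Lenstra, \emph{Factoring multivariate polynomials over finite fields}, J. Comput. System Sci. 30 (1985).
\bibitem{hwl} H. W. Lenstra, \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. 26 (1992).
\bibitem{thesis} O. Ossen, \emph{Semistable reduction of covers of degree $p$}, PhD thesis, arXiv:2404.16105.
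\bibitem{ossen} O. Ossen, \emph{Semistable reduction of plane quartics at $p=3$}, arXiv:2504.11179.
\bibitem{ssw} M. Schwegele, K. Stern, S. Wewers, \emph{Semistable reduction of smooth quartics}, arXiv:2606.13863.
\bibitem{serre} J.-P. Serre, \emph{Local fields}, Springer, 1979.
\bibitem{sw} K. Stern, S. Wewers, \emph{Models of hypersurfaces and Bruhat--Tits buildings}, arXiv:2501.02638.
\bibitem{sv} K.-O. St\"ohr, J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. 52 (1986).
\bibitem{tate} J. Tate, \emph{$p$-divisible groups}, in: Proceedings of a Conference on Local Fields, Springer, 1967.
\end{thebibliography}

\end{document}
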